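\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\len}{\mathrm{length}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\ve}{\varepsilon}

\numberwithin{equation}{section}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remarks}[equation]{Remarks}
\newtheorem{examples}[equation]{Examples}

\begin{document}

\title{The subgroup growth of free nilpotent groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 20E07, 20F18, 11M41}
\keywords{Subgroup growth, free nilpotent groups, zeta functions, Lyndon words}

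\begin{abstract}
We determine the degree of polynomial subgroup growth of the free nilpotent group of class $c$ on $d$ generators for all but finitely many pairs $(c,d)$. For the same pairs we obtain an asymptotic formula for the number of subgroups of bounded index. We also determine the degree of every pro-$p$ completion.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The subgroup zeta function of a finitely generated torsion-free nilpotent group $G$ was introduced by Grunewald, Segal and Smith in \cite{gss}. Its abscissa of convergence $\alpha(G)$ is the {\it degree of subgroup growth} of $G$. By a theorem of du Sautoy and Grunewald \cite{dsg}, this degree is rational, and the number $s_n(G)$ of subgroups of index at most $n$ is asymptotic to $Cn^{\alpha(G)}(\log n)^{b}$ for some $C>0$ and $b\geq0$. Their proof goes through a resolution of singularities and does not reveal the value of $\alpha(G)$. Finding this value is one of the basic problems of the subject. See \cite{ls,dsw,vol2}.

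The problem has remained open for the free nilpotent groups $F_{c,d}$ of class $c$ on $d$ generators, which have been test cases for the theory since \cite{gss}. The zeta functions of $F_{2,2}$, $F_{2,3}$ and $F_{3,2}$ are known explicitly (see \cite{gss,dsw}), and further computations in class $2$ appear in \cite{svv}. In general only estimates seem to have been published, such as those of \cite{gss,klo,sul}. More is known in class $2$ about {\it normal} subgroups \cite{vol1,paa}, and the degrees of the higher Heisenberg groups were found recently in \cite{sv}.

In this paper we compute $\alpha(F_{c,d})$ for all but finitely many pairs $(c,d)$ with $c,d\geq2$. Let $d_i$ be the rank of the $i$-th lower central factor of $F_{c,d}$, let $h=d_1+\dots+d_c$ be the Hirsch length, and set $N=\sum_{i<c/2}d_i+\frac12d_{c/2}$, where the last term is absent if $c$ is odd. We prove that
\[
\alpha(F_{c,d})=\max_{r\in\Z,\;r\geq0}\ \frac{r(h-r)+\ve}{N+r},
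\qquad
\ve=\begin{cases}1&\text{if $c$ is odd,}\\ 1/2&\text{if $c$ is even.}\end{cases}
\]
We also determine the exponent $b$, and we show that the same formula with $\ve=0$ gives the degree of the pro-$p$ completion of $F_{c,d}$ for every prime $p$. See Theorem \ref{main}. The pairs that we cover are specified by three explicit inequalities (Definition \ref{adm}). We do not determine the degree for the finitely many remaining pairs, and for some of them the formula is false. See Remark \ref{rems}(b).

The lower bound comes from lattices lying between a subalgebra $B$ and a multiple of $B$ that contains $[B,B]$. This device is well known. It underlies the general lower bounds in \cite[Chapter 5]{ls} and \cite{bps} and the bounds for subrings of $\Z^n$ in \cite{ish}. The main work lies in the matching upper bound. As in \cite{gss}, we count subalgebras one central layer at a time. We find that a subalgebra can be modified in many ways in the last layer only if most of its derived algebra is divisible by a high power of $p$. Using Lyndon words, we then show that the cheapest way to achieve such divisibility is the one used in the lower bound, and that every departure from it costs more in index than it gains in number.

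\smallskip

The paper is organized as follows. Section \ref{pre} fixes notation and collects the facts that we need about submodules, Lyndon words and the passage from groups to Lie rings. Section \ref{expo} defines the admissible pairs and shows that almost all pairs are admissible. Section \ref{std} constructs the subalgebras that give the lower bound. Section \ref{der}, which is the heart of the paper, bounds the distance from an arbitrary subalgebra to a standard one in terms of its derived algebra. Section \ref{cnt} turns this into a count that is uniform in $p$. The main theorem is proved in Section \ref{deg}.

\section{Preliminaries}\label{pre}

\subsection{Generalities}\label{gen}
If $x$ is a real number, $x_+$ denotes $\max\{x,0\}$. We fix integers $c,d\geq2$. Let $\mathcal L=\mathcal L_1\oplus\dots\oplus\mathcal L_c$ be the free nilpotent Lie ring of class $c$ on $d$ generators. By Witt's formula, the rank of $\mathcal L_i$ is
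\begin{equation}\label{witt}
d_i=\frac1i\sum_{j\mid i}\mu(j)\,d^{\,i/j}.
\end{equation}
We write $h_i=d_1+\dots+d_i$ and
\[
h=h_c,\qquad \nu=h_{\lfloor c/2\rfloor},\qquad q=d_{\lfloor c/2\rfloor+1},\qquad N=\sum_{i<c/2}d_i+\frac m2,
\]
where $m=d_{c/2}$ if $c$ is even and $m=0$ if $c$ is odd.

Given a prime $p$, we set $L=\mathcal L\otimes\Z_p$ and $L_i=\mathcal L_i\otimes\Z_p$. Symbols such as $L_{<i}$ and $L_{\geq i}$ denote the evident sums of homogeneous components, and $L_{c/2}=0$ if $c$ is odd. Note that
\begin{equation}\label{comm}
[L,L]=L_{\geq2}\qquad\text{and}\qquad[L_{\geq c/2},L_{>c/2}]=0 .
\end{equation}
A {\it subalgebra} will always mean a $\Z_p$-Lie subalgebra of finite index in $L$. Unless otherwise stated, implied constants depend only on $c$ and $d$. In particular, they do not depend on $p$.

If $A$ and $B$ are lattices in the same $\Q_p$-vector space, we set
\[
e(A,B)=\len\,A/(A\cap B),\qquad \dist(A,B)=e(A,B)+e(B,A).
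\]
If $A$ and $B$ have colengths $\ell(A)$ and $\ell(B)$ in a third lattice, then
\begin{equation}\label{dist}
\dist(A,B)=2e(A,B)+\ell(A)-\ell(B).
\end{equation}

\subsection{Counting submodules}
Let $W$ be a $\Z_p$-module that is generated by at most $h$ elements. For $j\geq1$ set
\[
g_j(W)=\dim_{\F_p}p^{j-1}W/p^{j}W .
\]
This is the minimal number of generators of $p^{j-1}W$. Hence it does not increase when $W$ is replaced by a submodule. If $W$ is finite, then $(g_j(W))_j$ is a partition of the length of $W$, which we call the {\it shape} of $W$.

\begin{lemma}\label{birk}\leavevmode
\begin{enumerate}
\item[(i)] The number of submodules of $W$ whose quotient is finite of shape $(r_j)$ is either zero or
\[
(1+O(p^{-1}))\,p^{\,\sum_j r_j(g_j(W)-r_j)} .
\]
It is nonzero if $r_j\leq g_j(W)$ for every $j$.
\item[(ii)] Let $B$ be a lattice of rank $k\leq h$ and let $t\geq0$ be an integer. The number of lattices $A$ such that $\dist(A,B)\leq t$ is $O((t+1)^{2h}p^{kt})$.
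\end{enumerate}
\end{lemma}
\begin{proof}
In (i) we may divide $W$ by a large power of $p$ and thus assume that $W$ is finite. Write $g_j=g_j(W)$. By duality and Birkhoff's formula \cite{bir,but}, the number in question is zero unless $r_j\leq g_j$ for every $j$, in which case it equals
\[
\prod_{j\geq1}p^{\,r_{j+1}(g_j-r_j)}\binom{g_j-r_{j+1}}{r_j-r_{j+1}}_{\!p}.
\]
At most $h$ of these Gaussian binomial coefficients differ from $1$, and the $j$-th one is a monic polynomial in $p$ of degree $(r_j-r_{j+1})(g_j-r_j)$. This proves (i).

For (ii), we first choose the sublattice $A\cap B$ of $B$, and then the dual of $A$ as a sublattice of the dual of $A\cap B$. There are at most $(t+1)^{2h}$ possibilities for the pair of shapes, and (i) applies to both choices.
\end{proof}

\subsection{Lyndon words}
We recall some facts from \cite[\S5.1]{reu}. The Lie ring $\mathcal L$ embeds in the free associative ring on $d$ letters modulo the words of length greater than $c$. We order words first by length and then lexicographically. Then $\mathcal L_i$ has a $\Z$-basis $(P_u)$, indexed by the Lyndon words $u$ of length $|u|=i$, such that $P_u$ is the sum of $u$ and an integral combination of larger words of length $i$. Further, if $u$ and $v$ are distinct Lyndon words, then $uv\neq vu$ and the smaller of these two words is a Lyndon word. We denote it by $u*v$.

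Every nonzero $x\in L$ can be written as $p^{a}x_0$ with $x_0\notin pL$. The smallest word $u$ that occurs in the reduction of $x_0$ modulo $p$ is a Lyndon word, and we call $p^{a}u$ the {\it initial term} of $x$. Suppose that $x$ and $y$ have initial terms $p^{a}u$ and $p^{b}v$, where $u\neq v$ and $|u|+|v|\leq c$. Since the order is compatible with concatenation, $[x,y]=xy-yx$ has initial term $p^{a+b}(u*v)$.

Let $A$ be a submodule of $L$. For every Lyndon word $u$ of length at most $c$, let $a_u$ be the least $a$ such that $p^{a}u$ is the initial term of an element of $A$, with $a_u=\infty$ if there is none. We call the $a_u$ the {\it exponents} of $A$. The dimension of $(A\cap p^{j}L)/(A\cap p^{j+1}L)$ is the number of words $u$ with $a_u\leq j$. Consequently, for every integer $w\geq0$,
\begin{equation}\label{exps}
\len\,(A+p^{w}L)/p^{w}L=\sum_u(w-a_u)_+ .
\end{equation}
In particular, if $A$ has finite index in a sum of homogeneous components of $L$, then its colength there is the sum of its finite exponents.

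\begin{lemma}\label{prod}
Let $A$, $B$ and $E$ be submodules of $L$ such that $[A,B]\subseteq E+p^{w}L$. Let $(a_u)$ and $(b_v)$ be the exponents of $A$ and $B$, and let $k\geq1$. Then
\[
\sum_{u,v}(w-a_u-b_v)_+\leq 2\,\len\,(E+p^{w}L)/p^{w}L,
\]
where the sum extends over the ordered pairs of distinct Lyndon words with $|v|=k$ and $|u|\leq c-k$.
\end{lemma}
\begin{proof}
The exponent of $E+p^{w}L$ at $u*v$ is at most $a_u+b_v$. A given word equals $u*v$ for at most two of the indicated pairs, because $v$ must be its prefix or its suffix of length $k$. Now apply \eqref{exps} to $E+p^{w}L$.
\end{proof}

\subsection{Groups and Lie rings}\label{grp}
Let $G=F_{c,d}$ and let $G_p$ be the pro-$p$ completion of $G$. We write $\zeta_G(s)=\sum_\Gamma[G:\Gamma]^{-s}$, where $\Gamma$ runs over the subgroups of finite index. We define $\zeta_{G_p}(s)$ and $\zeta_{\mathcal L,p}(s)$ in the same way, using the open subgroups of $G_p$ and the subalgebras of $L$, respectively. The abscissa of convergence of $\zeta_{G_p}$ is denoted by $\alpha(G_p)$. The rational Lie algebra of $G$ is $\mathcal L\otimes\Q$. We will use the following results.
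\begin{enumerate}
\item[(a)] $\zeta_G(s)=\prod_p\zeta_{G_p}(s)$, and $\zeta_{G_p}(s)=\zeta_{\mathcal L,p}(s)$ for all but finitely many $p$ \cite[\S1 and Theorem 4.1]{gss}.
\item[(b)] There exist $C>0$ and an integer $b\geq0$ such that $s_n(G)\sim Cn^{\alpha(G)}(\log n)^{b}$ \cite[Theorem 1.1]{dsg}.
\end{enumerate}
The next lemma deals with the primes that are excluded in (a).

\begin{lemma}\label{bad}
For every prime $p$, the series $\zeta_{G_p}$ and $\zeta_{\mathcal L,p}$ have the same abscissa of convergence.
\end{lemma}
\begin{proof}
In this proof, bounds may depend on $p$. The logarithm identifies $G_p$ with a compact open subgroup of $L\otimes\Q_p$, endowed with the Campbell--Hausdorff multiplication. Additive Haar measure is a Haar measure for this multiplication.

If $t$ is fixed and large, then $\exp(p^{t}H)$ is an open subgroup of $G_p$ for every subalgebra $H$. Its index is a constant multiple of $[L:H]$, and it determines $H$. This gives one inequality.

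Conversely, $G_p$ is torsion-free and has finite rank. By \cite[Theorems 3.10 and 4.5]{ddms}, every open subgroup $\Gamma$ of $G_p$ contains a uniform normal subgroup $U$ of bounded index. By \cite[\S\S4.3 and 4.5]{ddms}, $\log U$ is a lattice that is closed under the bracket. For a suitable fixed $t$, the lattice $p^{t}\log U$ is therefore a subalgebra of $L$ whose index is at most a constant multiple of $[G_p:\Gamma]$, and $\log\Gamma\subseteq p^{-t}\log U$. The set $\exp(p^{-t}\log U)$ has $p^{th}$ times the measure of $U$, so it contains at most $p^{th}$ cosets of $U$. Since $\Gamma$ is a union of such cosets, only a bounded number of subgroups $\Gamma$ give rise to the same $U$. This gives the other inequality.
\end{proof}

\section{Admissible pairs}\label{expo}

For $0\leq\ve\leq1$, set
\begin{equation}\label{alpha}
\alpha_\ve=\max_{r\in\Z,\;r\geq0}\ \frac{r(h-r)+\ve}{N+r},
\qquad
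\kappa_\ve=\frac{N\alpha_\ve-\ve}{h-\alpha_\ve}.
\end{equation}
Clearly $0<\alpha_\ve<h$. An integer $r\geq0$ at which the maximum is attained will be called {\it optimal} (for $\ve$). The definition of $\alpha_\ve$ can be restated as
\begin{equation}\label{opt}
r(h-r-\alpha_\ve)\leq N\alpha_\ve-\ve\qquad(r\in\Z,\ r\geq0),
\end{equation}
with equality if, and only if, $r$ is optimal. Thus there are either one or two optimal integers, and they do not exceed $h$.

\begin{lemma}\label{conv}
Let $r\geq0$ be an integer and let $\lambda\geq0$. Then
\[
r(h-\lambda-r-\alpha_\ve)\leq
\begin{cases}
N\alpha_\ve-\ve-\kappa_\ve\lambda&\text{if $\lambda<h-\alpha_\ve$,}\\
-r^{2}&\text{if $\lambda\geq h-\alpha_\ve$.}
\end{cases}
\]
\end{lemma}
\begin{proof}
The second inequality is clear. Both sides of the first are affine functions of $\lambda$. It holds at $\lambda=0$ by \eqref{opt}, and at $\lambda=h-\alpha_\ve$ it reads $-r^{2}\leq0$.
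\end{proof}

Set $w_0=1$ if $c$ is odd and $w_0=2$ if $c$ is even.

\begin{definition}\label{adm}
The pair $(c,d)$ is called {\it admissible} if the following conditions hold for both $\ve=0$ and $\ve=1/w_0$.
\begin{enumerate}
\item[(i)] $\alpha_\ve\geq10(\nu+2)$, and $m\geq4$ if $c$ is even.
\item[(ii)] For every integer $i$ such that $c/2<i<c$,
\[
\alpha_\ve\Big(1-\frac{d_{c-i}}{d_i}\Big)\geq h_i+2+\frac{2\nu(\nu+2)}{q}.
\]
\item[(iii)] We have
\[
\kappa_\ve\geq\sum_{c/2<i<c}\frac{2\alpha_\ve}{d_i}+\frac{4(\nu+2)}{q}+\frac{\alpha_\ve}{m-1}+\frac{16(\nu+2)}{m},
\]
where the last two terms are omitted if $c$ is odd.
\end{enumerate}
\end{definition}

\begin{proposition}\label{almost}
All but finitely many pairs $(c,d)$ with $c,d\geq2$ are admissible.
\end{proposition}
\begin{proof}
In this proof, implied constants are absolute. An infinite set of pairs contains a sequence along which either $d\to\infty$, or $d$ is constant and $c\to\infty$. It suffices to show that the terms of such a sequence are eventually admissible.

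By \eqref{witt}, $d^{\,i}/2i\leq d_i\leq d^{\,i}/i$, whence $h_i\asymp d^{\,i}/i$. Thus
\[
h\asymp d^{\,c}/c,\qquad N\asymp\nu\asymp d^{\lfloor c/2\rfloor}/c=o(h),\qquad \nu=O(q).
\]
Taking $r=\lceil\sqrt{hN}\,\rceil$ in \eqref{alpha}, we obtain
\[
h-\alpha_\ve\leq\frac{hN+r^{2}}{N+r}\leq3\sqrt{hN}.
\]
Therefore $\alpha_\ve\sim h$ and $\kappa_\ve\gg\sqrt{hN}$. In particular, (i) eventually holds.

The right-hand side of (iii) is $O(h/d_{\lceil c/2\rceil})$, and
\[
\frac{\sqrt{hN}}{h/d_{\lceil c/2\rceil}}\asymp\frac{d^{\lceil c/2\rceil/2}}{c}\longrightarrow\infty .
\]
Thus (iii) eventually holds.

The last two terms in (ii) are $o(h)$. Hence it remains to check that
\begin{equation}\label{half}
\frac{d_{c-i}}{d_i}+\frac{h_i}{h}\leq\frac12+o(1)
\end{equation}
uniformly for $c/2<i<c$. Put $t=2i-c\geq1$. Then $d_{c-i}/d_i\leq2(1+t)d^{-t}\leq4/d$ and $h_i/h\leq h_{c-1}/h=O(1/d)$. This proves \eqref{half} when $d\to\infty$. Now let $d$ be constant, so that $d_{j}/d_{j+1}$ and $h_j/h_{j+1}$ tend to $1/d\leq1/2$ as $j\to\infty$. If $i\geq3c/4$, then the first term of \eqref{half} is $o(1)$ and the second is at most $1/d+o(1)$. If $i<3c/4$, then the first term is at most $1/d+o(1)$ and the second is $o(1)$.
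\end{proof}

\section{The standard subalgebras}\label{std}

For every integer $w\geq0$, consider the lattice
\begin{equation}\label{bw}
B_w=p^{w}L_{<c/2}\,\oplus\,p^{\lfloor w/2\rfloor}L_{c/2}\,\oplus\,L_{>c/2}.
\end{equation}
Its colength in $L$ is $Nw$ if $w_0$ divides $w$, and $Nw-m/2$ otherwise.

\begin{lemma}\label{sandwich}
Assume that $w_0$ divides $w$. Then every lattice $H$ such that $p^{w}B_w\subseteq H\subseteq B_w$ is a subalgebra.
\end{lemma}
\begin{proof}
It suffices to check that $[B_w,B_w]\subseteq p^{w}B_w$. The bracket of the first summand of \eqref{bw} with itself lies in $p^{2w}L\subseteq p^{w}B_w$. Its brackets with the other two summands lie in $p^{w}L_{>c/2}$, and so does the bracket of the second summand with itself. The remaining brackets vanish by \eqref{comm}.
\end{proof}

A subalgebra $H$ as in the lemma will be called {\it standard of depth $w$ and shape $(r_1,\dots,r_w)$} if $B_w/H$ has that shape. Lemma \ref{birk}(i) yields the following statement.

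\begin{proposition}\label{lower}
Assume that $w_0$ divides $w$, and let $h\geq r_1\geq\dots\geq r_w\geq0$. The standard subalgebras of depth $w$ and shape $(r_1,\dots,r_w)$ have colength $\sum_{j=1}^{w}(N+r_j)$ in $L$, and their number is
\[
(1+O(p^{-1}))\,p^{\,\sum_jr_j(h-r_j)}.
\]
\end{proposition}

\section{The derived algebra of a subalgebra}\label{der}

In this section and the next we assume that $(c,d)$ is admissible. We fix $\ve\in\{0,1/w_0\}$ and write $\alpha=\alpha_\ve$ and $\kappa=\kappa_\ve$.

Let $H$ be a subalgebra of colength $\ell$. Let $\gr_iH$ be the projection of $H\cap L_{\geq i}$ to $L_i$, and let $\ell_i$ be its colength in $L_i$. Then $\ell=\ell_1+\dots+\ell_c$. Set $H'=H+L_c$. Since $L_c$ is central,
\begin{equation}\label{same}
[H',H']=[H,H].
\end{equation}
For $j\geq1$, let
\[
\lambda_j=h-g_j(L/[H,H]).
\]
The sequence $(\lambda_j)$ is nonnegative and nondecreasing. Since $p^{2\ell}L_{\geq2}\subseteq[H,H]\subseteq L_{\geq2}$, we have $\lambda_j=h-d$ for $j>2\ell$. Further, $h-d>h-\alpha$ by Definition \ref{adm}(i).

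\begin{definition}\label{level}
The {\it level} of $H$ is the number $w$ of indices $j$ such that $\lambda_j<h-\alpha$.
\end{definition}

Thus $0\leq w\leq2\ell$. We will compare $H'$ with $B_w$. The failure of $[H,H]$ to be divisible by $p^{w}$ is measured by
\begin{equation}\label{Lam}
\Lambda=\lambda_1+\dots+\lambda_w=\len\,([H,H]+p^{w}L)/p^{w}L .
\end{equation}
Set
\[
X=\sum_{i<c/2}(\ell_i-wd_i),\qquad Y=\ell_{c/2}-\frac{wm}2,\qquad D=\sum_{c/2<i<c}\ell_i,
\]
where $Y=0$ if $c$ is odd. The numbers $X$ and $Y$ may be negative, and
\begin{equation}\label{ell}
\ell=Nw+X+Y+D+\ell_c .
\end{equation}

These numbers do not detect whether $H$ is homogeneous, so we need two more. Let $\pi\colon L\to L_{<c/2}$ be the projection, and let $M$ be the projection to $L_{c/2}$ of
\[
H''=\{x\in H:\pi(x)\in p^{w}L\}.
\]
Note that $M\supseteq\gr_{c/2}H$ when $c$ is even. Let $(m_u)$ be the exponents of $M$. We set
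\[
S=e(\pi(H),p^{w}L_{<c/2})=\len\,H/H'',\qquad T=\sum_{|u|=c/2}\Big(\frac w2-m_u\Big)_{\!+},
\]
so that $T=0$ if $c$ is odd.

\begin{lemma}\label{lemX}
We have
\[
(-X)_+\leq\sum_{c/2<i<c}\frac{2\Lambda+d_{c-i}\,\ell_i}{d_i}.
\]
\end{lemma}
\begin{proof}
Let $c/2<i<c$. The bracket of an element of $L_{\geq c-i}$ and an element of $L_{\geq i}$ depends only on their components of degrees $c-i$ and $i$. Hence $[\gr_{c-i}H,\gr_iH]\subseteq[H,H]$. We apply Lemma \ref{prod} to these two modules, with $k=i$ and $E=[H,H]$, and drop the positive parts. By \eqref{Lam}, this gives
\[
w\,d_{c-i}\,d_i-d_i\,\ell_{c-i}-d_{c-i}\,\ell_i\leq2\Lambda .
\]
Dividing by $d_i$ and summing over $i$, we obtain the stated bound for $-X$. Since this bound is nonnegative, it also holds for $(-X)_+$.
\end{proof}

\begin{lemma}\label{lemS}
We have $qS\leq2\Lambda+\nu D$.
\end{lemma}
\begin{proof}
Let $A=\pi(H)$ and $B=H'\cap L_{>c/2}$, with exponents $(a_u)$ and $(b_v)$. By \eqref{comm} and \eqref{same}, $[A,B]=[H,B]\subseteq[H,H]$. Put $k=\lfloor c/2\rfloor+1$. There are $q$ Lyndon words $v$ of length $k$. The sum of the corresponding $b_v$ is at most the colength of $B$ in $L_{>c/2}$, which is $D$.

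Let $\mathcal U$ be the set of words $u$ such that $a_u<w$. It has at most $\nu$ elements, and each of them satisfies $|u|<c/2$ and therefore $|u|\leq c-k$. By \eqref{exps}, $\sum_{u\in\mathcal U}(w-a_u)=S$. Now Lemma \ref{prod} yields
\[
2\Lambda\geq\sum_{u\in\mathcal U}\ \sum_{|v|=k}(w-a_u-b_v)\geq qS-\nu D .\qedhere
\]
\end{proof}

\begin{lemma}\label{lemY}
Assume that $c$ is even. Then
\begin{enumerate}
\item[(i)] $(-Y)_+\leq\Lambda/(m-1)$,
\item[(ii)] $T\leq4\Lambda/m+2Y_+$, and
\item[(iii)] $m/2\leq2T+Y_+$ if $w$ is odd.
\end{enumerate}
\end{lemma}
\begin{proof}
Below, $u$ and $v$ run over the $m$ Lyndon words of length $c/2$. Put $x_u=w/2-m_u$ and $\sigma=\sum_ux_u$. Since $M\supseteq\gr_{c/2}H$, we have $\sum_um_u\leq\ell_{c/2}$, that is, $\sigma\geq-Y$.

By \eqref{comm}, the bracket of two elements of $H''$ is congruent modulo $p^{w}L$ to the bracket of their components of degree $c/2$. Hence $[M,M]\subseteq[H,H]+p^{w}L$, and Lemma \ref{prod} gives
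\begin{equation}\label{mid}
\sum_{u\neq v}(x_u+x_v)_+\leq2\Lambda .
\end{equation}
The left-hand side is at least $2(m-1)\sigma$, which proves (i).

Next let $\mathcal U$ be the set of words $u$ with $x_u>0$. Keeping only the terms of \eqref{mid} with $u\in\mathcal U$, we obtain
\[
2\Lambda\geq\sum_{u\in\mathcal U}\sum_{v\neq u}(x_u+x_v)=(m-2)T+|\mathcal U|\,\sigma\geq(m-2)T-mY_+ .
\]
Since $m\geq4$, (ii) follows.

Finally, if $w$ is odd, then $|x_u|\geq1/2$ for every $u$. Thus $m/2\leq\sum_u|x_u|=2T-\sigma\leq2T+Y_+$.
\end{proof}

Let $\overline H$ and $\overline B_w$ be the images of $H$ and $B_w$ in $L/L_{>c/2}$, which is a lattice of rank $\nu$. Consider the nonnegative integer
\begin{equation}\label{Del}
\Delta=2S+4T+X_++2Y_+ .
\end{equation}

\begin{proposition}\label{close}
We have $\dist(\overline H,\overline B_w)\leq\Delta$. Further, if $\Delta=D=0$, then $w_0$ divides $w$ and $H'=B_w$.
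\end{proposition}
\begin{proof}
The sublattice $H''$ has colength $S$ in $H$. The colength of $H\cap B_w$ in $H''$ equals $e(M,p^{\lfloor w/2\rfloor}L_{c/2})$, which is at most $T$ by \eqref{exps}. Hence $e(\overline H,\overline B_w)\leq S+T$. The colength of $\overline H$ is $Nw+X+Y$. By Lemma \ref{lemY}(iii), the colength of $\overline B_w$ is at least $Nw-2T-Y_+$. The first assertion now follows from \eqref{dist}.

If $\Delta=0$, then $\overline H=\overline B_w$, and $w_0$ divides $w$ by Lemma \ref{lemY}(iii). If also $D=0$, then $H'$ contains $L_{>c/2}$, whence $H'=B_w$.
\end{proof}

The next inequality is the reason for Definition \ref{adm}. Its left-hand side will bound the number of choices for $H'$, and its right-hand side records their cost.

\begin{proposition}\label{key}
We have
\[
(\nu+2)\Delta+\sum_{c/2<i<c}(h_i+2)\,\ell_i\ \leq\ \alpha(X+Y+D)+\kappa\Lambda .
\]
\end{proposition}
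\begin{proof}
If $c$ is odd, the terms below that involve $m$ are to be omitted. By Lemmas \ref{lemS} and \ref{lemY}(ii),
\[
\Delta\leq X_++10Y_++\frac{2\nu}{q}D+\Big(\frac4q+\frac{16}m\Big)\Lambda .
\]
We multiply this inequality by $\nu+2$. By Definition \ref{adm}(i),
\[
(\nu+2)(X_++10Y_+)\leq\alpha(X_++Y_+)=\alpha(X+Y)+\alpha(-X)_++\alpha(-Y)_+ .
\]
We bound the last two terms by means of Lemmas \ref{lemX} and \ref{lemY}(i). The total coefficient of $\Lambda$ that results is the right-hand side of Definition \ref{adm}(iii). Consequently
\[
(\nu+2)\Delta\leq\alpha(X+Y)+\kappa\Lambda+\sum_{c/2<i<c}\Big(\frac{\alpha\,d_{c-i}}{d_i}+\frac{2\nu(\nu+2)}{q}\Big)\ell_i .
\]
By Definition \ref{adm}(ii), the coefficient of $\ell_i$ above is at most $\alpha-h_i-2$. The proposition follows.
\end{proof}

\section{The number of subalgebras}\label{cnt}

We keep the notation of Section \ref{der}. Let $(r_j)$ be the shape of $H'/H$, so that $\sum_jr_j=\ell_c$. The {\it type} of $H$ is the collection
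\[
\tau=\big((\ell_i)_i,\ (\lambda_j)_j,\ (r_j)_j,\ \Delta\big).
\]
It determines $\ell,w,\Lambda,X,Y$ and $D$. We attach to it the integer
\begin{equation}\label{dim}
\dim\tau=\nu\Delta+\sum_{c/2<i<c}h_i\ell_i+\sum_{j\geq1}r_j(h-\lambda_j-r_j).
\end{equation}

\begin{proposition}\label{count}
There exists a constant $K$, depending only on $c$ and $d$, with the following properties.
\begin{enumerate}
\item[(i)] The subalgebras of colength $\ell$ have $O((\ell+1)^{K})$ different types.
\item[(ii)] The number of subalgebras of colength $\ell$ and type $\tau$ is $O((\ell+1)^{K}p^{\dim\tau})$.
\end{enumerate}
\end{proposition}
\begin{proof}
Since $w\leq2\ell$, we have $\Delta=O(\ell)$. The sequences $(\lambda_j)$ and $(r_j)$ are monotone, take values in $\{0,\dots,h\}$ and are constant for $j>2\ell$. This proves (i).

To prove (ii), we construct $H$ in stages and suppress factors that are polynomial in $\ell$. By Proposition \ref{close} and Lemma \ref{birk}(ii), there are at most $p^{\nu\Delta}$ choices for $\overline H$.

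Next let $c/2<i<c$. The image of $H$ in $L/L_{>i}$ has colength $\ell_i$ in the inverse image of its image in $L/L_{\geq i}$. That inverse image is a lattice of rank $h_i$, so there are at most $p^{h_i\ell_i}$ choices at this stage.

Once these choices have been made, $H'$ is known. By \eqref{same}, $H$ corresponds to a submodule of $W=H'/[H',H']$ whose quotient has shape $(r_j)$. Since $W$ is a submodule of $L/[H,H]$, we have $g_j(W)\leq h-\lambda_j$. Lemma \ref{birk}(i) now bounds the number of choices for $H$ by $O\big(p^{\sum_jr_j(h-\lambda_j-r_j)}\big)$.
\end{proof}

\begin{proposition}\label{excess}
If $\tau$ is the type of a subalgebra of colength $\ell$, then
\[
\dim\tau-\alpha\ell\ \leq\ -\ve w-2(\Delta+D)-\sum_{j>w}r_j^{2}.
\]
\end{proposition}
\begin{proof}
By \eqref{ell} and \eqref{dim}, $\dim\tau-\alpha\ell$ is the sum of
\[
\nu\Delta+\sum_{c/2<i<c}h_i\ell_i-\alpha(X+Y+D)
\]
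and
\begin{equation}\label{top}
-\alpha Nw+\sum_{j\geq1}r_j(h-\lambda_j-r_j-\alpha).
\end{equation}
The first expression is at most $\kappa\Lambda-2(\Delta+D)$ by Proposition \ref{key}. The second is at most $-\ve w-\kappa\Lambda-\sum_{j>w}r_j^{2}$ by Lemma \ref{conv}, Definition \ref{level} and \eqref{Lam}.
\end{proof}

A subalgebra will be called {\it extremal} if it is standard of depth $w_0$ and each of the $w_0$ entries of its shape is optimal for $\ve=1/w_0$.

\begin{corollary}\label{gap}
Let $\ve=1/w_0$. There exists $\delta>0$, depending only on $c$ and $d$, such that the type $\tau$ of every non-extremal subalgebra of colength $\ell\geq1$ satisfies
\[
\dim\tau-\alpha\ell\leq-\max\{1+\delta,\ \delta\ell\}.
\]
\end{corollary}
\begin{proof}
By \eqref{ell} and \eqref{Del}, $\ell\leq(N+h)w+\Delta+D+\sum_{j>w}r_j$. Thus the proposition gives $\dim\tau-\alpha\ell\leq-\ve\ell/(N+h)$. Since $\alpha$ is rational and $\dim\tau$ is an integer, it remains to show that a subalgebra $H\neq L$ with $\dim\tau-\alpha\ell\geq-1$ is extremal.

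For such an $H$, the proposition shows that $\Delta=D=0$ and $w\leq w_0$. By Proposition \ref{close}, $w\in\{0,w_0\}$ and $H'=B_w$. If $w=0$, then $H'=L$ and $H\supseteq[L,L]\supseteq L_c$ by \eqref{same}, so that $H=L$. Hence $w=w_0$. The proposition now forces $r_j=0$ for $j>w_0$, so $H$ is standard of depth $w_0$. Finally, $\dim\tau-\alpha\ell$ is equal to \eqref{top}, because $H'=B_w$ gives $X=Y=0$. Therefore
\[
-1\leq\dim\tau-\alpha\ell\leq\sum_{j=1}^{w_0}\big(r_j(h-r_j-\alpha)-N\alpha\big).
\]
By \eqref{opt}, each of the $w_0$ terms on the right is at most $-1/w_0$, with equality only if $r_j$ is optimal. Thus $H$ is extremal.
\end{proof}

\section{The degree of subgroup growth}\label{deg}

Let $\beta$ be the number of shapes of extremal subalgebras. If exactly one integer is optimal for $\ve=1/w_0$, then $\beta=1$. If two integers are optimal, then $\beta=w_0+1$.

\begin{theorem}\label{main}
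Let $(c,d)$ be an admissible pair. By Proposition {\rm\ref{almost}}, this excludes only finitely many pairs with $c,d\geq2$. Let $G=F_{c,d}$.
\begin{enumerate}
\item[(i)] The degree of subgroup growth of $G$ is
\[
\alpha(G)=\max_{r\in\Z,\;r\geq0}\ \frac{r(h-r)+1/w_0}{N+r}.
\]
\item[(ii)] There exists a constant $C>0$ such that
\[
s_n(G)\sim C\,n^{\alpha(G)}(\log n)^{\beta-1}\qquad(n\to\infty).
\]
\item[(iii)] For every prime $p$, the degree of subgroup growth of the pro-$p$ completion of $G$ is
\[
\alpha(G_p)=\max_{r\in\Z,\;r\geq0}\ \frac{r(h-r)}{N+r}.
\]
\end{enumerate}
\end{theorem}
\begin{proof}
We begin with (iii) and take $\ve=0$. By Propositions \ref{count} and \ref{excess}, $L$ has $O((\ell+1)^{2K}p^{\alpha_0\ell})$ subalgebras of colength $\ell$. Hence $\zeta_{\mathcal L,p}(s)$ converges for $s>\alpha_0$. Now let $r$ be optimal for $\ve=0$. For every multiple $w$ of $w_0$, the standard subalgebras of depth $w$ and shape $(r,\dots,r)$ correspond to the direct summands of corank $r$ of $(\Z/p^{w})^{h}$. They have colength $\ell=w(N+r)$, and there are at least $p^{wr(h-r)}=p^{\alpha_0\ell}$ of them. Thus $\zeta_{\mathcal L,p}$ diverges at $\alpha_0$, and (iii) follows from Lemma \ref{bad}.

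Now take $\ve=1/w_0$ and write $\alpha=\alpha_\ve$. Let $k_1,\dots,k_\beta$ be the colengths that correspond to the $\beta$ extremal shapes. By Proposition \ref{lower} and the case of equality in \eqref{opt}, the number of extremal subalgebras of the $i$-th shape is $(1+O(p^{-1}))\,p^{\alpha k_i-1}$. Let $\delta\leq1$ be as in Corollary \ref{gap}. By that corollary and Proposition \ref{count}, for real $s\geq\alpha$ the remaining proper subalgebras contribute
\[
O\Big(\sum_{\ell\geq1}(\ell+1)^{2K}p^{-\max\{1+\delta,\,\delta\ell\}}\Big)=O(p^{-1-\delta})
\]
to $\zeta_{\mathcal L,p}(s)$. Consequently
\begin{equation}\label{euler}
\zeta_{\mathcal L,p}(s)=1+\sum_{i=1}^{\beta}p^{-1-k_i(s-\alpha)}+O(p^{-1-\delta}),
\end{equation}
uniformly in $p$ and in $s\geq\alpha$.

Since $\alpha>\alpha_0$, part (iii) shows that every factor $\zeta_{G_p}$ converges at $\alpha$. Thus \eqref{euler} and statement (a) of Subsection \ref{grp} yield
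\[
\zeta_G(s)\asymp\prod_{i=1}^{\beta}\zeta\big(1+k_i(s-\alpha)\big)\asymp(s-\alpha)^{-\beta}\qquad(\alpha<s\leq\alpha+1),
\]
where $\zeta$ is the Riemann zeta function. This proves (i).

By statement (b) of Subsection \ref{grp}, $s_n(G)\sim Cn^{\alpha}(\log n)^{b}$ for some $b$. Partial summation then gives $\zeta_G(s)\asymp(s-\alpha)^{-b-1}$ as $s$ decreases to $\alpha$. Hence $b=\beta-1$, which proves (ii).
\end{proof}

\begin{examples}\leavevmode
\begin{enumerate}
\item[(a)] Let $(c,d)=(3,10)$. Then $(d_1,d_2,d_3)=(10,45,330)$, $h=385$ and $N=\nu=10$. The pair is admissible, and $53$ is the only optimal integer. Hence $s_n(F_{3,10})\sim Cn^{17597/63}$.
\item[(b)] Let $(c,d)=(2,30)$. Then $h=465$, $N=15$ and $\nu=m=30$. The pair is admissible, and $70$ is the only optimal integer. Hence $s_n(F_{2,30})\sim Cn^{3253/10}$.
\end{enumerate}
\end{examples}

\begin{remarks}\label{rems}\leavevmode
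\begin{enumerate}
\item[(a)] The maximum of $r(h-r)/(N+r)$ over real $r\geq0$ is $(\sqrt{h+N}-\sqrt N\,)^{2}$. Since $N=o(h)$, the theorem shows that $h-\alpha(F_{c,d})\sim2\sqrt{hN}$ as $h\to\infty$. For fixed $c$, this difference has order $d^{\,(c+\lfloor c/2\rfloor)/2}$.
\item[(b)] Some pairs must be excluded from the theorem. The Heisenberg group $F_{2,2}$ has degree $2$ \cite{gss}, whereas the maximum in part (i) equals $5/4$. We have not tried to optimize the constants in Definition \ref{adm}.
\item[(c)] If two integers are optimal, then they are consecutive and their sum is $h-\alpha(G)$, by \eqref{opt}. Hence a logarithm can occur in part (ii) only when $\alpha(G)$ is an integer.
\end{enumerate}
\end{remarks}

\end{document}
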